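\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ul}{B^{\sigma}_{\mathrm{ul}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}

\title{Global classical solutions and zero relaxation limit for hyperbolic balance laws with one conserved quantity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study hyperbolic systems with stiff relaxation, in any space dimension, whose equilibrium equation is a scalar conservation law. We assume spectral conditions which hold, in particular, under a dissipative entropy and the Shizuta--Kawashima condition. Data of small amplitude then generate global classical solutions that are bounded uniformly in time and in the relaxation time. As the relaxation time tends to zero, these solutions converge to the Kruzhkov entropy solution for all times, shocks included. No monotonicity, invariant region, bound on the total variation or decay at infinity is required. The proof combines frequency-localized energy estimates at critical regularity with a Harnack-type gradient estimate, which takes the place of the missing maximum principle. Applications are given to the multidimensional Jin--Xin system and to the two-dimensional Saint-Venant equations with Froude number less than two.
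\end{abstract}

\noindent\textbf{Keywords:} balance laws; zero relaxation limit; entropy solutions; classical solutions; uniformly local Besov spaces

\noindent\textbf{AMS subject classification:} 35L60, 35L65, 35B25

\section{Introduction}
This paper deals with $N$-component systems of balance laws
\begin{equation}\label{sys}
U_t+\sum_{j=1}^dF^j(U)_{x_j}=\frac1\e G(U),\qquad
U=\begin{pmatrix}w\\ z\end{pmatrix},\quad G=\begin{pmatrix}0\\ g\end{pmatrix},
\end{equation}
where $t\ge0$, $x\in\R^d$ $(d\ge1)$, $w\in\R$ and $z\in\R^{N-1}$. The functions $F^j$ and $G$ are smooth on an open subset of $\R^N$, and $\e>0$ is the relaxation time. We prescribe
\begin{equation}\label{data}
U(0,x)=U_0(x),\qquad x\in\R^d.
\end{equation}
When $\e$ is small, the source drives $U$ to the curve $z=z_e(w)$ on which $g$ vanishes. One therefore expects $w$ to approach the entropy solution of
\begin{equation}\label{scl}
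w_t+\dv f(w)=0,\qquad f^j(w)=F^j_1(w,z_e(w)).
\end{equation}
This is how kinematic waves are derived in river hydraulics and traffic flow \cite{Wh}, and it underlies relaxation schemes \cite{JX}. The general picture was set out by Liu \cite{Liu} and by Chen, Levermore and Liu \cite{CLL}.

As long as the solution of \eqref{scl} is smooth, the limit is justified by Yong's theory \cite{Y1}. After shocks have formed, the known results rely on special structure. In one dimension they use invariant regions and compensated compactness for $2\times2$ systems \cite{CLL}, or the particular form of the Jin--Xin model \cite{N1,Bi}. In several dimensions, convergence to the entropy solution was proved for kinetic and semilinear models built to be order preserving, by Perthame and Tadmor \cite{PT}, Katsoulakis and Tzavaras \cite{KT} and Natalini \cite{N2}. Hwang and Tzavaras \cite{HT} used averaging lemmas to obtain compactness of relaxation approximations when the flux is nondegenerate. For a general quasilinear system with $d\ge2$, to our knowledge, it has remained open whether solutions even exist, for small $\e$, beyond the first shock of \eqref{scl}.

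For fixed $\e$, small solutions near an equilibrium are global under a dissipative entropy and the Shizuta--Kawashima ([SK]) condition \cite{SK,HN,Y2,KY}. Xu and Kawashima \cite{XK} reached the critical space $B^{1+d/2}_{2,1}$, and Crin-Barat and Danchin \cite{CD} weakened the assumption on low frequencies. These theorems do not survive the limit $\e\to0$. Indeed, scaling $\e$ to $1$ turns the data into $U_0(\e x)$, and the low-frequency norms that have to be small then blow up. The scale-invariant norm $\dot B^{d/2}_{2,1}$ is admissible in \cite{CD,CSZ} under structural conditions that rule out a nonlinear flux $f$. The recent results for large data \cite{Pe,PSX,CJ} concern overdamped limits, which are parabolic and free of shocks.

We solve the problem for data whose amplitude is small, independently of $\e$.

\subsection{Problem setting}
Fix a constant state $\bar U=(\bar w,\bar z)$ with $g(\bar U)=0$.

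\begin{defn}\label{hyp}
The system \eqref{sys} is \emph{strictly stable} at $\bar U$ if the following hold.
\begin{itemize}
\item[(H1)] The eigenvalues of $D_zg(\bar U)$ have negative real parts.
\item[(H2)] There is a smooth, symmetric, positive definite matrix $S(U)$ such that all $S(U)DF^j(U)$ are symmetric.
\item[(H3)] For $\xi\in\R^d\setminus\{0\}$, the eigenvalues of $DG(\bar U)-i\sum_j\xi_jDF^j(\bar U)$ have negative real parts. For small $\xi$, the one near $0$ has real part at most $-c|\xi|^2$, with $c>0$.
\item[(H4)] $\langle S(\bar U)DG(\bar U)r,r\rangle<0$ whenever $r$ is a real eigenvector of $\sum_j\omega_jDF^j(\bar U)$ for some $\omega\in\mathbb S^{d-1}$.
\end{itemize}
\end{defn}

\begin{rem}
Suppose that \eqref{sys} has an entropy in the sense of \cite{KY}, with a one-dimensional space of collision invariants, and satisfies [SK]. This is the setting of \cite{XK} with one conservation law. Let $S$ be the Hessian of the entropy. Then (H1) and (H2) hold, and $S\,DG(\bar U)$ is symmetric and nonpositive with kernel $\ker DG(\bar U)$. Hence (H4) is the [SK] condition, and (H3) follows from \cite{SK}. Definition \ref{hyp} itself asks for no entropy compatible with the source.
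\end{rem}

By (H1), the zeros of $g$ near $\bar U$ form a smooth curve $z=z_e(w)$. We take $\bar w=0$ and put $V=(w,v)$, $v=z-z_e(w)$. For $\e=1$ the system becomes
\begin{equation}\label{V}
V_t+\sum_{j=1}^dA^j(V)V_{x_j}=\tilde G(V),\qquad \tilde G(w,0)=0.
\end{equation}
It has a symmetrizer $A^0(V)$, and its first equation is
\begin{equation}\label{cons}
w_t+\dv\Phi(V)=0,\qquad \Phi(w,0)=f(w).
\end{equation}
The equilibria are $V_k=(k,0)$, and $D\tilde G(V_k)=\operatorname{diag}(0,D_zg)$. Conditions (H3) and (H4) are unaffected by this change of unknown.

To identify the limit we use the following result. Set $q_k(\lambda)=\sgn(\lambda-k)(f(\lambda)-f(k))$.

\begin{thm}[\cite{Kr,DP}; see \cite{CH} for bounded data]\label{mv}
Let $w_0\in L^\infty(\R^d)$ and let $\nu_{t,x}$ be a Young measure supported in a fixed compact interval. Suppose that
\begin{equation}\label{kru}
\int_0^\infty\!\!\int\Big(\langle\nu,|\lambda-k|\rangle\psi_t+\langle\nu,q_k\rangle\cdot\nabla\psi\Big)dx\,dt+\int|w_0-k|\psi(0,x)\,dx\ge0
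\end{equation}
for all $k\in\R$ and all nonnegative $\psi\in C_c^\infty(\R^{1+d})$. Then $\nu_{t,x}$ is the Dirac mass at $w(t,x)$, where $w$ is the Kruzhkov solution of \eqref{scl} with data $w_0$.
\end{thm}

\subsection{Main results}
Throughout, $\sigma=1+d/2$, and $\ul$ is the uniformly local version of $B^\sigma_{2,1}$ defined in Section~\ref{s2}. Its elements need not decay at infinity. We begin with global existence.

\begin{thm}\label{T1}
Let \eqref{sys} be strictly stable at $\bar U$. There are $\delta_0,C_0>0$, independent of $\e$, such that if
\begin{equation}\label{small}
\|U_0(\e\,\cdot)-\bar U\|_{\ul}\le\delta_0,
\end{equation}
then \eqref{sys}--\eqref{data} has a unique solution $U\in C^1([0,\infty)\times\R^d)$, and
\[
\sup_{t\ge0}\|U(t,\e\,\cdot)-\bar U\|_{\ul}\le C_0\|U_0(\e\,\cdot)-\bar U\|_{\ul}.
\]
\end{thm}

The second theorem is the zero relaxation limit.

\begin{thm}\label{T2}
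Let \eqref{sys} be strictly stable at $\bar U$, and let $\delta_0$ be small enough. Suppose that $U_0^\e$ satisfies \eqref{small} and that $U_0^\e\to(w_0,z_0)$ in $L^1_{\rm loc}$ as $\e\to0$. Then the solutions $U^\e=(w^\e,z^\e)$ satisfy
\[
U^\e\to(w,z_e(w))\quad\text{in }L^p_{\rm loc}([0,\infty)\times\R^d),\quad 1\le p<\infty,
\]
where $w$ is the Kruzhkov solution of \eqref{scl} with data $w_0$. Moreover, $z^\e-z_e(w^\e)=O(\e^{1/2})$ in $L^2_{\rm loc}([0,\infty)\times\R^d)$.
\end{thm}

Condition \eqref{small} is in effect a condition on the amplitude alone.

\begin{cor}\label{C1}
There is $\delta_*>0$ with the following property. Let $\|U_0-\bar U\|_{L^\infty}\le\delta_*$. Then Theorems \ref{T1} and \ref{T2} apply to the mollifications of $U_0$ at scale $\e$. If also $U_0\in\ul$, with a norm of any size, they apply to $U_0$ itself for all small $\e$.
\end{cor}

\begin{rem}
The flux $f$ is arbitrary, and the data need not be at equilibrium. A single entropy inequality would not identify the limit: higher-order regularizations of nonconvex laws can produce nonclassical shocks \cite{JMS}. Theorem \ref{T2} excludes this at small amplitude. Classical solutions cannot be expected at large amplitude, because strong relaxation fronts contain subshocks \cite{Wh}. We obtain no rate for $w^\e-w$, and the proof does not extend to several conserved quantities.
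\end{rem}

\begin{rem}
We follow the scheme of Xu and Kawashima \cite{XK}. High frequencies are damped by dyadic energy estimates with a compensating matrix, and low frequencies are controlled by a separate nonlinear argument. In \cite{XK} that argument is the $L^2$ entropy estimate, which is not available here.

Our substitute starts from the fact that, over a time $\tau$, the linearized flow acts on $w$ as a \emph{nonnegative} kernel, up to an error $O(e^{-c\tau})$. For a fixed $\tau$ these errors would accumulate. We therefore let $\tau$ grow as $w$ approaches a given level $k$. This yields a bound on the gradient of $\log|w-k|$ away from the places where positive and negative parts of $w-k$ cancel (Proposition \ref{key}). Both the uniform bound and Kruzhkov's inequalities follow from it.

The positivity of the kernel is proved by the saddle-point method of local limit theorems \cite{Ri}. The gradient bound is in the spirit of Hamilton's estimate for the heat equation \cite{Ha}. Uniformly local spaces for hyperbolic systems go back to Kato \cite{Ka}.
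\end{rem}

Section~\ref{s2} introduces the function spaces, and Section~\ref{s3} contains the local theory. The gradient estimate and Theorem \ref{T1} are proved in Section~\ref{s4}, and Theorem \ref{T2} in Section~\ref{s5}. Two examples are treated in Section~\ref{s6}. The Appendix (Section~\ref{s7}) establishes the properties of the linearized system; it does not depend on Sections \ref{s2}--\ref{s6}.

\medskip\noindent\textbf{Notations.} $C$ and $c$ are positive constants, uniform for $k$ in a small interval $[-k_0,k_0]$. $B(x,\rho)$ is the closed ball, $y_\pm=\max(\pm y,0)$, and $[X]'$ is the symmetric part of a matrix $X$. Lipschitz constants in space-time refer to the distance $|t-t'|+|x-x'|$. We fix $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. We also fix an even, nonnegative $\phi\in C_c^\infty(B(0,1))$ with integral one.

\section{Littlewood--Paley theory and functional spaces}\label{s2}
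Let $\Delta_q$ $(q\ge-1)$ be the inhomogeneous dyadic blocks. For $q\ge0$, the spectrum of $\Delta_qZ$ lies in $\frac342^q\le|\xi|\le\frac832^q$. We write $B^s=B^s_{2,1}$, and use the Besov and Chemin--Lerner norms
\[
\|Z\|_{B^s}=\sum_q2^{qs}\|\Delta_qZ\|_{L^2},\qquad
\|Z\|_{\widetilde L^\infty_T(B^s)}=\sum_q2^{qs}\|\Delta_qZ\|_{L^\infty_T(L^2)}.
\]
The following facts are standard \cite[Chapter 2]{BCD}, \cite[Section 2]{XK}.

\begin{prop}\label{lp}
The spaces $B^{\sigma-1}$ and $B^\sigma$ are algebras, and $B^\sigma\hookrightarrow C_b^1$. Functions in $C_b^{[\sigma]+1}$ are multipliers on both. If $\Gamma$ is smooth, $\Gamma(0)=0$ and $\|Z\|_{L^\infty}$ is small, then $\|\Gamma(Z)\|_{B^\sigma}\le C\|Z\|_{B^\sigma}$. Finally,
\[
\|[a,\Delta_q]\nabla Z\|_{L^2}\le Cc_q2^{-q\sigma}\|\nabla a\|_{B^{\sigma-1}}\|Z\|_{B^\sigma},\qquad\sum_qc_q\le1.
\]
\end{prop}

\begin{defn}
$\ul$ is the space of functions $Z$ with
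\[
\|Z\|_{\ul}=\sup_{x\in\R^d}\|\chi(\cdot-x)Z\|_{B^\sigma}<\infty.
\]
\end{defn}

By Proposition \ref{lp}, the norms of $U-\bar U$ and $V$ in $\ul$ are comparable when they are small. A partition of unity gives, for $\rho\ge1$,
\begin{equation}\label{cut}
\|\chi((\cdot-x)/\rho)Z\|_{B^\sigma}\le C\rho^d\sup_{|x'-x|\le2\rho+1}\|\chi(\cdot-x')Z\|_{B^\sigma}.
\end{equation}

\begin{lem}\label{dil}
For $0<\e\le1/2$, $\|Z(\e\,\cdot)\|_{\ul}\le C(\|Z\|_{L^\infty}+\e\|Z\|_{\ul})$.
\end{lem}
\begin{proof}
On $B(x,2)$ we have $Z(\e\,\cdot)=Y(\e\,\cdot)$ with $Y=\chi(\cdot-\e x)Z$. After dilation, the sum of the blocks $\Delta_qY$ with $2^q\le1/\e$ is bounded in $C_b^{[\sigma]+1}$ by $C\|Z\|_{L^\infty}$. Each remaining block, after dilation, has $B^\sigma$ norm at most
\[
C(\e2^q)^\sigma\e^{-d/2}\|\Delta_qY\|_{L^2}=C\e2^{q\sigma}\|\Delta_qY\|_{L^2}.
\]
Summing over $q$ proves the lemma.
\end{proof}

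This gives the second assertion of Corollary \ref{C1}. The first holds because $\|\phi*Z\|_{\ul}\le C\|Z\|_{L^\infty}$.

\section{Local existence}\label{s3}
Replacing $U(t,x)$ by $U(\e t,\e x)$, we take $\e=1$ and study \eqref{V}. All solutions below take values in a fixed small ball about $0$. Let $\Lambda\ge1+\sup|f'|$ bound the characteristic speeds on this ball, and put $\Lambda_1=8\sqrt d\,\Lambda$. Two $C^1$ solutions obey the classical estimate in cones \cite{Da}
\begin{equation}\label{cone}
\|V(t)-V'(t)\|_{L^2(B(x,\rho))}\le Ce^{Ct}\|V(0)-V'(0)\|_{L^2(B(x,\rho+\Lambda t))},
\end{equation}
where $C$ depends on their $C^1$ bounds. In particular, $C^1$ solutions are locally unique.

For $|k|\le k_0$ we set
\[
a_k(t,x)=\|\chi(\cdot-x)(V(t)-V_k)\|_{B^\sigma},\qquad W=\phi*w,\qquad y=W-k.
\]
On $B(x,1)$ we have $|V-V_k|+|\nabla V|+|V_t|\le Ca_k(t,x)$. Let
\[
M(\zeta)=D\tilde G(V_k)-\sum_j\zeta_jA^j(V_k),\qquad \cS(t)=e^{tM(\nabla)},\qquad b=f'(k).
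\]
The kernel of $\cS(t)$ is supported in $B(0,\Lambda t)$. The function $Z=V-V_k$ solves
\begin{equation}\label{Z}
\begin{gathered}
Z_t=M(\nabla)Z+\mathcal N,\\
\mathcal N=\tilde G(V)-D\tilde G(V_k)Z-\sum_j\big(A^j(V)-A^j(V_k)\big)Z_{x_j}.
\end{gathered}
\end{equation}

The next proposition says that, after a fixed time, the whole solution is controlled by the smoothed conserved quantity.

\begin{prop}\label{loc}
There is $C_1\ge1$ such that for every large $T$ there are $\delta_T,C_T>0$ with the following property. If $\sup_xa_k(t_0,x)\le\delta_T$, then the solution exists on $[t_0,t]$, where $t=t_0+T$. With $\cA=\sup_{B(x,\Lambda_1T)}a_k(t_0,\cdot)$, it satisfies
\begin{align}
a_k(s,x)&\le C_T\cA\qquad(t_0\le s\le t),\label{la}\\
a_k(t,x)&\le C_1\sup_{B(x,T)}|y(t)|+C_1T^{-2}\cA,\label{lb}\\
|y_t(t,x)|&\le C_1\sup_{B(x,T)}|\nabla y(t)|+C_1T^{-2}\cA.\label{lc}
\end{align}
\end{prop}
\begin{proof}
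Take $t_0=0$. Fix $x$ and let $Z_0=\chi((\cdot-x)/\rho)(V(0)-V_k)$, with $\rho=(\Lambda+2)T$. By \eqref{cut}, $\|Z_0\|_{B^\sigma}\le CT^d\cA$. The local theory of symmetrizable systems \cite[Section 3]{XK} gives a solution $V_k+Z$ with data $V_k+Z_0$. It is continuous with values in $V_k+B^\sigma$, and can be continued while $\|Z\|_{B^\sigma}$ is small.

Put $Z_q=\Delta_qZ$. By Proposition \ref{lp},
\[
\partial_tZ_q+\sum_jA^j(V_k+Z)\partial_jZ_q-D\tilde G(V_k)Z_q=R_q,
\]
where
\[
\|R_q\|_{L^2}+2^{-q}\|\Delta_q\mathcal N\|_{L^2}\le r_q:=Cc_q(t)2^{-q\sigma}\|Z\|_{B^\sigma}^2.
\]
Let $E_q=\int\langle A^0(V_k+Z)Z_q,Z_q\rangle dx$ and $L=-A^0(V_k)D\tilde G(V_k)$. The symmetric energy estimate reads
\begin{equation}\label{en}
\frac{d}{dt}E_q+2\int\langle LZ_q,Z_q\rangle dx\le C\|Z\|_{B^\sigma}\|Z_q\|_{L^2}^2+Cr_q\|Z_q\|_{L^2}.
\end{equation}
We integrate in time, sum over $q$ and apply Gronwall's inequality. If $\delta_T$ is small, $Z$ exists on $[0,T]$ and $\|Z\|_{\widetilde L_T^\infty(B^\sigma)}\le C_T\|Z_0\|_{B^\sigma}$. By \eqref{cone}, the solutions obtained from different centres agree on the overlaps of their cones. They define $V$, with $V=V_k+Z$ on $[0,T]\times B(x,2T)$. This proves existence and \eqref{la}.

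For large $q$, add to $E_q$ the term
\[
(2\pi)^{-d}\int|\xi|^{-1}\langle-i\tilde K(\xi/|\xi|)\hat Z_q,\hat Z_q\rangle d\xi,
\]
with $\tilde K$ from Proposition \ref{spec}(i), and differentiate this term by means of \eqref{Z}. There is a fixed $q_1\ge0$ such that, for $q\ge q_1$, the sum $\mathcal L_q$ is comparable to $\|Z_q\|_{L^2}^2$ and satisfies $\mathcal L_q'+c\mathcal L_q\le Cr_q\mathcal L_q^{1/2}$. Hence
\begin{equation}\label{hf}
\sum_{q\ge q_1}2^{q\sigma}\|Z_q(T)\|_{L^2}\le Ce^{-cT}\|Z_0\|_{B^\sigma}+C_T\|Z_0\|_{B^\sigma}^2.
\end{equation}
Duhamel's formula also gives $\|Z(T)-\cS(T)Z_0\|_{L^2}\le C_T\|Z_0\|_{B^\sigma}^2$.

Let $\Pi$ be the projector of Proposition \ref{spec}(ii). Near $\xi=0$, the range of $\Pi(i\xi)$ is spanned by a smooth vector $r(\xi)$ with first component $1$. Let $\cK_1$ be the Schwartz function with $\hat\cK_1=\vartheta r/\hat\phi$, where $\vartheta$ is a smooth cut-off with small support that equals $1$ near $0$. Put $Y=\phi*Z_1(T)$, where $Z_1$ now denotes the first component of $Z$.

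Since $(I-re_1^\top)\Pi=0$, Proposition \ref{spec} gives $|(I-\vartheta re_1^\top)e^{TM(i\xi)}|\le Ce^{-cT}$. We use this for the blocks $q<q_1$ and \eqref{hf} for the others. For $T$ large and then $\delta_T$ small,
\[
\|Z(T)-\cK_1*Y\|_{B^\sigma}\le Ce^{-cT}\|Z_0\|_{B^\sigma}+C_T\|Z_0\|^2_{B^\sigma}\le T^{-2}\cA.
\]
Also $\|Y\|_{C^1_b}\le C\|Z(T)\|_{L^2}\le CT^d\cA$, and $Y=y(T)$ on $B(x,T)$. Outside $B(0,T-2)$, each derivative of $\cK_1$ has $L^1$ norm $O(T^{-d-2})$. This proves \eqref{lb}. The same argument for $\nabla(\cK_1*Y)=\cK_1*\nabla Y$ bounds $|\nabla V(T)|$ on $B(x,1)$. Then \eqref{lc} follows from $y_t=-\phi*\dv\Phi(V)$.
\end{proof}

\section{\textit{A priori} estimate and global existence}\label{s4}
We measure the local coexistence of the two signs of $y$ by
\[
\Sigma_\rho(t,x)=\min\Big(\int_{B(x,\rho)}y_+(t),\ \int_{B(x,\rho)}y_-(t)\Big).
\]
For $\tau\ge1$, let $\cA_\tau(t,x)$ be the supremum of $a_k$ over the cylinder
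\begin{equation}\label{cyl}
[(t-2\tau)_+,t]\times B(x,\Lambda_1\tau).
\end{equation}
The constant $c_0>0$ below is that of Lemma \ref{step}.

\begin{prop}\label{key}
There are positive constants $R,K,C_2,\eta$ and $\gamma,\mu\le1/2$ with the following property. Let $V$ be a solution on $[0,T_*]$, $T_*<\infty$, with $a_k\le\eta$, and suppose that $a_k(0,\cdot)\le\delta$ for some $\delta>0$. Let $0<\Xi\le\eta$ be a function on $[0,T_*]\times\R^d$ such that $\log\Xi$ is $\gamma$-Lipschitz and
\begin{equation}\label{floor}
\Xi(0,x)\ge K\delta,\qquad \Xi(t,x)\ge K\min_{t\le s\le t+1}\Sigma_R(s,x)\quad(t\le T_*-1).
\end{equation}
Put $u=|y|+\Xi$. Then $\log u$ is $\mu$-Lipschitz, and
\begin{equation}\label{concl}
|y_t|\le\mu u,\qquad \cA_\tau\le C_2e^{c_0\tau/2}u\quad(\tau\ge1).
\end{equation}
\end{prop}

We first deduce global existence.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\delta=\|V(0)\|_{\ul}>0$. Suppose that $V$ exists on $[0,T_*]$ with $a_0\le\eta_1$, where $\eta_1$ is a small fixed constant. The function
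\[
m(t)=\sup_{[0,t]\times\R^d}W_+
\]
is Lipschitz and nondecreasing, and $m(0)\le C\delta$.

Fix $t$ and take $k=m(t)$. Then $y\le0$ on $[0,t]$, so $\Sigma_R=0$ there. Since $a_k(0,\cdot)\le\delta+Ck$, Proposition \ref{key} applies on $[0,t]$ with $\Xi(s)=K(\delta+Ck)e^{-\gamma s}$, provided $\eta_1$ is small. It gives
\[
|W_t|\le k-W+\Xi\quad\text{on }[0,t]\times\R^d.
\]
Suppose that $m(t)>m(t-\theta)$ for a small $\theta>0$. Choose $(s,x)$ with $t-\theta<s\le t$ and $W(s,x)\ge k-\theta^2$. On the segment $[t-\theta,s]\times\{x\}$ we have $k-W=O(\theta)$. Therefore $m(t)-m(t-\theta)\le\theta\,\Xi(t-\theta)+O(\theta^2)$, and
\[
m'(t)\le K(\delta+Cm(t))e^{-\gamma t}\quad\text{for a.e. }t.
\]
Gronwall's inequality yields $m\le C\delta$. The same argument applies to $W_-$, so $|W|\le C\delta$.

Now use \eqref{la} and \eqref{lb} with $k=0$ and a fixed $T$ such that $C_1T^{-2}\le1/2$. They give $a_0\le C_3\delta$ on $[0,T_*]$, with $C_3$ independent of $T_*$. If $\delta$ is small, Proposition \ref{loc} extends $V$ to $[0,T_*+T]$ with $a_0\le C_TC_3\delta\le\eta_1$. Induction completes the proof.
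\end{proof}

The proof of Proposition \ref{key} is divided into three lemmas. The first describes the evolution over a time $\tau$ in terms of the probability density $P_\tau$ of Proposition \ref{ker}. We write $\mathbf m=\int xP_\tau\,dx$.

\begin{lem}\label{step}
There are $c_0,\tau_*>0$ such that, for $\tau\ge\tau_*$ and $t\ge2\tau$,
\begin{equation}\label{rep}
y(t)=P_\tau*y(t-\tau)+\dv\cJ(t),
\end{equation}
where
\begin{equation}\label{J}
|\cJ|+|\dv\cJ|+|\nabla\dv\cJ|\le C\big(e^{-c_0\tau}\cA_\tau+\tau^{d+2}\cA_\tau^2\big).
\end{equation}
Moreover, for any $|\lambda|\le k_0$,
\begin{equation}\label{Jc}
\big|\cJ(t,x)-\mathbf m(\lambda-k)+\tau(f(\lambda)-f(k))\big|\le C_\tau\sup|V-V_\lambda|,
\end{equation}
where the supremum is over the cylinder \eqref{cyl}.
\end{lem}
\begin{proof}
Let $t_0=t-2\tau$, $Z=V-V_k$ and $Z^\ell(s)=\cS(s-t_0)Z(t_0)$. By Proposition \ref{spec}(iii), the kernel of $\phi*\cS(s)$ is bounded uniformly in $s$, together with its derivatives. It is supported in $B(0,1+\Lambda s)$. Since $|\mathcal N|\le Ca_k^2$, Duhamel's formula bounds $\phi*(Z-Z^\ell)$ and its spatial derivatives by $C\tau^{d+1}\cA_\tau(t,x)^2$ on $[t_0,t]\times B(x,\Lambda\tau)$.

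By \eqref{cons}, $y(s)-\phi*Z_1^\ell(s)=\dv\mathcal R(s)$, where
\[
\mathcal R(s)=-\int_{t_0}^s\phi*\big(\Phi(V)-\Phi(V_k)-D\Phi(V_k)Z^\ell\big)\,ds'.
\]
On the same set, $\mathcal R$ and its spatial derivatives are $O(\tau^{d+2}\cA_\tau^2)$. We obtain
\[
y(t)-P_\tau*y(t-\tau)=\cK*Z(t_0)+\dv\big(\mathcal R(t)-P_\tau*\mathcal R(t-\tau)\big),
\]
with
\[
\hat\cK=\hat\phi\,e_1^\top\big(e^{2\tau M(i\xi)}-\hat P_\tau e^{\tau M(i\xi)}\big).
\]
Propositions \ref{spec} and \ref{ker} give $|\hat\cK|\le Ce^{-c\tau}|\hat\phi|$. Thus $|\cK|+|\nabla\cK|\le Ce^{-c\tau}$. The kernel $\cK$ is supported in $B(0,1+2\Lambda\tau)$, and $\hat\cK(0)=0$ because $e_1^\top M(0)=0$. Integrating in one variable at a time, we write $\cK=\dv\vec\cK$, where $\vec\cK$ is supported in the circumscribed cube and bounded by $C\tau e^{-c\tau}$. Then \eqref{rep} and \eqref{J} hold with
\[
\cJ=\vec\cK*Z(t_0)+\mathcal R(t)-P_\tau*\mathcal R(t-\tau).
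\]

This expression is a Lipschitz function, in the supremum norm, of the restriction of $V$ to \eqref{cyl}. To prove \eqref{Jc} it therefore suffices to evaluate it at $V\equiv V_\lambda$. In that case $Z^\ell\equiv(\lambda-k)e_1$, and the terms in $\mathcal R$ add up to $-\tau(f(\lambda)-f(k)-b(\lambda-k))$. Since $M(0)e_1=0$ and $e_1^\top M(0)=0$, the kernel of $e_1^\top\cS(s)e_1$ has integral $1$ and first moment $sb$. Hence $\int\vec\cK e_1=-\int x\,\cK e_1=\mathbf m-\tau b$, and \eqref{Jc} follows.
\end{proof}

We decrease $c_0$, if necessary, so that it serves as $c$ in Proposition \ref{ker}. The remaining constants are chosen in the order
\[
T,\quad\mu,\quad\kappa,\quad h_0,\quad T_1,\quad\gamma,\quad K,\quad\eta.
\]
Here $T$, $h_0$, $T_1$, $K$ are large, $\kappa$, $\gamma$, $\eta$ are small, and $\mu$ is defined by $e^{\mu(\Lambda_1+1)T}=2$. We take $T$ so large that $(\Lambda_1+2)\mu\le c_0/2$, and we set
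\[
\tau_0=\sqrt{2h_0}+1,\qquad R=\Lambda\tau_0,\qquad C_2=4C_1.
\]
Under the hypotheses of Proposition \ref{key}, define
\[
h_1=h_0+\log\frac u\Xi,\qquad h_2=\log\frac1u,\qquad\Theta=1+\frac1{h_1}-\frac1{h_2}.
\]
For small $\eta$ we have $h_1,h_2\ge h_0\ge4$, so $3/4\le\Theta\le5/4$. The important property of $\Theta$ is that it decreases as $u$ increases. We shall propagate the bounds
\begin{equation}\label{boot}
|\nabla y|\le\kappa\Theta u,\qquad|y_t|\le\mu u/2.
\end{equation}

On the initial interval $[0,T_1]$, where $T_1\ge T$, repeated use of \eqref{la} gives $a_k\le C(T_1)\delta\le C(T_1)\Xi/K$. So for large $K$,
\begin{equation}\label{init}
a_k\le u\le2\Xi,\qquad|\nabla y|\le\kappa u/2,\qquad|y_t|\le\mu u/4\qquad(t\le T_1).
\end{equation}

\begin{lem}\label{L2}
If \eqref{boot} holds on $[0,t_*]$, then on this interval $\log u$ is $\mu$-Lipschitz, $\cA_\tau\le C_2e^{c_0\tau/2}u$, and $|y_t|\le\mu u/4$.
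\end{lem}
\begin{proof}
The first assertion holds when $2\kappa+\gamma\le\mu$ and $\gamma\le\mu/2$. Next, $a_k\le C_2u$ on $[0,T]$ by \eqref{init}. If this bound holds at time $t-T$, then \eqref{lb} and the choice of $\mu$ give
\[
a_k(t,x)\le(2C_1+2C_1C_2T^{-2})u(t,x)\le C_2u(t,x).
\]
So it holds on $[0,t_*]$, and the bound on $\cA_\tau$ follows from $(\Lambda_1+2)\mu\le c_0/2$. Finally, for $t\ge T$, \eqref{lc} gives $|y_t|\le(4C_1\kappa+2C_1C_2T^{-2})u$. Since $\mu$ is a constant multiple of $1/T$, this is at most $\mu u/4$ for $T$ large and then $\kappa$ small.
\end{proof}

\begin{lem}\label{L3}
There is $\alpha>0$ such that, if \eqref{boot} holds on $[0,t_*]$, then for $T_1\le t\le t_*$,
\[
|\nabla y|\le\kappa\Big(\Theta-\frac{\alpha}{8(\sqrt h+1)^3}\Big)u,\qquad h=\min(h_1,h_2).
\]
\end{lem}
\begin{proof}
Fix $(t,x)$. Unmarked quantities are evaluated at this point. Choose $\tau\in[\sqrt h,\sqrt h+1]$ so as to minimize $\Sigma_R(t-\tau,x)$. Lemma \ref{L2} and \eqref{init} give $h_1\le h_0+1+t$. Hence $2\tau\le t$ if $T_1$ is large, and $\tau\ge\tau_*$ if $h_0$ is large.

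We write $\tilde y,\tilde u,\tilde\Xi,\tilde\Theta$ for the corresponding functions at time $t-\tau$ on $B(x,\Lambda\tau)$. Angle brackets denote the average with respect to $P_\tau(x-\cdot)$. In this proof, $C$ does not depend on $h_0$. Since $u\le e^{-h}\le e^{-(\tau-1)^2}$, Lemmas \ref{step} and \ref{L2} give
\begin{equation}\label{err}
|y-\langle\tilde y\rangle|+|\nabla y-\nabla(P_\tau*\tilde y)(x)|\le Ce^{-c_0\tau/2}u.
\end{equation}

\emph{Step 1: the average of $\tilde u$.} We claim that
\begin{equation}\label{avg}
\langle\tilde u\rangle\le\big(1+Ce^{-c_0\tau/2}+e^{-\tau}\big)u.
\end{equation}
We start from the identity
\[
\langle\tilde u\rangle=|\langle\tilde y\rangle|+2\min(\langle\tilde y_+\rangle,\langle\tilde y_-\rangle)+\langle\tilde\Xi\rangle.
\]

Suppose first that $h_1\ge2h_0$. Then $\log(u/\Xi)\ge h_1/2\ge(\tau-1)^2/2$, whereas $\tilde\Xi\le e^{C\tau}\Xi$ and $\tilde u\ge e^{-C\tau}u$. For large $h_0$, it follows that $\tilde\Xi\le e^{-\tau}u$ and $\tilde\Xi<\tilde u$. Thus $\tilde y$ has no zero in the ball, and the minimum vanishes. Now \eqref{err} gives \eqref{avg}.

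Suppose next that $h_1<2h_0$. Then $\tau\le\tau_0$ and $\Lambda\tau\le R$. By \eqref{floor} and the choice of $\tau$, the minimum is at most $C\Sigma_R(t-\tau,x)\le Ce^{\gamma\tau_0}\Xi/K$. Also $\langle\tilde\Xi\rangle\le e^{(\Lambda+1)\gamma\tau_0}\Xi$. If $\gamma$ and $1/K$ are small in terms of $\tau_0$, the last two terms of the identity add up to at most $(1+e^{-\tau_0})\Xi$. Again \eqref{avg} follows.

\emph{Step 2: the gain at higher levels.} By Proposition \ref{ker} there is $c_1>0$ such that, for large $h_0$,
\[
|\nabla P_\tau|\le\frac\kappa4P_\tau\quad\text{on }\mathcal B:=B(b\tau,c_1\kappa\tau).
\]
We also have $\int_{\R^d\setminus\mathcal B}P_\tau\le Ce^{-2\alpha\tau}$, where $\alpha$ is a small constant multiple of $\kappa^2$. We may assume that $\alpha\le\min(1/4,c_0/2)$ and $(\Lambda+1)\gamma\le\alpha/2$.

Put $\ell=e^{\alpha\tau}u$. Wherever $|\tilde y|>\ell$, we have $\tilde u\ge e^{\alpha\tau}u$ and $\tilde\Xi\le e^{\alpha\tau/2}\Xi$. At such points,
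\[
\tilde\Theta\le\Theta^*:=1+\frac1{h_1+\alpha\tau/2}-\frac1{h_2-\alpha\tau}.
\]
Here $\Theta^*\ge1/2$, and
\begin{equation}\label{gain}
\Theta-\Theta^*\ge\frac{\alpha\tau}{4h_1^2}+\frac{\alpha\tau}{h_2^2}\ge\frac{\alpha\tau}{4h^2}\ge\frac\alpha{4\tau^3}.
\end{equation}

\emph{Step 3: splitting the derivative.} Let $\varphi$ be the odd $C^1$ function with $\varphi(s)=s$ for $0\le s\le\ell$ and $\varphi(s)=2\sqrt{\ell s}-\ell$ for $s\ge\ell$. It satisfies
\[
0<\varphi'\le1,\qquad|\varphi(s)|\le2|s|\varphi'(s),\qquad|\varphi(s)|\le2\sqrt{\ell|s|}.
\]
We write
\[
\nabla(P_\tau*\tilde y)(x)=\big\langle(1-\varphi'(\tilde y))\nabla\tilde y\big\rangle+\big(\nabla P_\tau*\varphi(\tilde y)\big)(x).
\]
The first integrand vanishes unless $|\tilde y|>\ell$. By \eqref{boot} and Step 2, the first term is therefore at most $\kappa\Theta^*\langle(1-\varphi'(\tilde y))\tilde u\rangle$. In the second term, the part of $\nabla P_\tau$ inside $\mathcal B$ contributes at most
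\[
\frac\kappa2\langle\varphi'(\tilde y)|\tilde y|\rangle\le\kappa\Theta^*\langle\varphi'(\tilde y)\tilde u\rangle.
\]
Outside $\mathcal B$ we use $|\nabla P_\tau|\le CP_\tau+Ce^{-c_0\tau}$. By the Cauchy--Schwarz inequality, the contribution is at most
\[
C\sqrt{\ell\langle\tilde u\rangle}\,e^{-\alpha\tau}+C\tau^de^{-c_0\tau}\sup\tilde u\le Ce^{-\alpha\tau/2}u.
\]
Adding these bounds, and using \eqref{err} and \eqref{avg}, we find
\[
|\nabla y|\le\big(\kappa\Theta^*+Ce^{-\alpha\tau/2}\big)u.
\]
Since $\tau\ge\sqrt{h_0}$, we have $Ce^{-\alpha\tau/2}\le\kappa\alpha/(8\tau^3)$ for large $h_0$. The lemma follows from \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
On $[0,T_*]$ we have $u\ge\Xi\ge K\delta e^{-\gamma T_*}$, so $h$ is bounded. The function $y$ has bounded space-time derivatives up to order two, because $y_t=-\dv(\phi*\Phi(V))$. Hence $|\nabla y|/u$, $|y_t|/u$ and $\Theta$ are Lipschitz in $t$, u\-ni\-form\-ly in $x$. By \eqref{init} and Lemmas \ref{L2} and \ref{L3}, whenever \eqref{boot} holds on $[0,t_*]$, it holds there with a uniform positive margin. By continuity, \eqref{boot} holds on $[0,T_*]$. Lemma \ref{L2} then gives the conclusion.
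\end{proof}

\section{The zero relaxation limit}\label{s5}
We now prove Theorem \ref{T2}. Let $V(t,x)=V^\e(\e t,\e x)$ be the rescaled solution. By Theorem \ref{T1}, $|V|\le k_*/2$ for some $k_*=C\delta_0$. For $|k|\le k_*$ we have $a_k\le\delta:=C\delta_0$.

Write $\Sigma=\Sigma_{R+1}$, extended by zero to $t<0$, and $\mathcal E(t,x)=e^{-\gamma(|t|+|x|)}$. Define
\begin{equation}\label{Xi}
\Xi=\Xi_k=K\delta e^{-\gamma t}+K_1\,\mathcal E*\Sigma,
\end{equation}
where the convolution is in space-time. Then $\log\Xi$ is $\gamma$-Lipschitz and $\Xi\le C\delta_0$. We have $\Sigma(s,x')\ge\Sigma_R(s,x)$ for $|x'-x|\le1$, so \eqref{floor} holds for a fixed $K_1$. If $\delta_0$ is small, Proposition \ref{key} therefore applies on every finite time interval.

The first lemma is a discrete form of Kruzhkov's inequality. The cancellation between the two signs of $y$ appears in it as a dissipation, and it will absorb the error.

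\begin{lem}\label{L4}
One can fix $\tau$ and $\beta>0$ such that, for small $\delta_0$ and $t\ge2\tau$,
\begin{equation}\label{dk}
|y(t)|-P_\tau*|y(t-\tau)|-\dv(\varsigma\cJ)+\beta\,\Sigma(t-\tau,x-b\tau)\le\frac{\beta\,\Xi}{2K_1\|\mathcal E\|_{L^1}}.
\end{equation}
Here $\varsigma=\phi*\sgn y(t)$.
\end{lem}
\begin{proof}
Multiplying \eqref{rep} by $\sgn y(t)$ gives
\begin{align*}
|y(t)|\le{}&P_\tau*|y(t-\tau)|-2\min_\pm P_\tau*y_\pm(t-\tau)+\dv(\varsigma\cJ)\\
&+(\sgn y-\varsigma)\dv\cJ-\nabla\varsigma\cdot\cJ.
\end{align*}
If $\sqrt\tau\ge R+1$, the lower bound in Proposition \ref{ker} shows that twice the minimum is at least $\beta\,\Sigma(t-\tau,x-b\tau)$, with $\beta=c\tau^{-d/2}$.

The last two terms vanish at $x$ unless $y(t)$ has a zero in $B(x,1)$. If it has one, then $u(t,x)\le e^{\mu+\gamma}\Xi(t,x)$. By \eqref{J} and \eqref{concl}, these terms are then at most
\[
\big(Ce^{-c_0\tau/2}+C_\tau\delta_0\big)\Xi,
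\]
with $C$ independent of $\tau$. It remains to choose $\tau$ large and then $\delta_0$ small.
\end{proof}

From now on $\tau$ is fixed. Let $\Psi=(1+t^2+|x|^2)^{-(d+2)/2}$. We consider smooth functions $\psi\ge0$ on $\R^{1+d}$ whose derivatives of order at most two are $O(\Psi)$, and we write $\psi_\e(t,x)=\psi(\e t,\e x)$. For $t_1\ge2\tau$, put
\begin{gather*}
X(\psi)=\e^d\int_0^\infty\!\!\int\Sigma\,\psi_\e,\qquad X_0(\psi)=\e^d\int_0^{t_1}\!\!\int\Sigma\,\psi_\e,\\
I(\psi)=\e^d\int_{t_1}^\infty\!\!\int\Big(\psi_\e\big(|y(t)|-P_\tau*|y(t-\tau)|\big)+\varsigma\cJ\cdot\nabla\psi_\e\Big).
\end{gather*}
A fixed translation changes $\psi_\e$ by $O(\e\Psi_\e)$, and $\mathcal E*\psi_\e=\|\mathcal E\|_{L^1}\psi_\e+O(\e\Psi_\e)$. So \eqref{dk} and \eqref{Xi} give
\begin{equation}\label{main}
I(\psi)+\frac\beta2X(\psi)\le\beta X_0(\psi)+C\e X(\Psi)+Ce^{-\gamma t_1},
\end{equation}
with $C$ independent of $t_1$, $k$ and $\e$. Shifting the variables in $I$ and using Taylor's formula, we also get
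\begin{equation}\label{I}
\begin{aligned}
I(\psi)={}&\e^{d+1}\int_{t_1}^\infty\!\!\int\Big(-|y|\,(\tau\psi_t+\mathbf m\cdot\nabla\psi)_\e+\varsigma\cJ\cdot(\nabla\psi)_\e\Big)\\
&-\e^d\int_{t_1-\tau}^{t_1}\!\int|y|\,\psi_\e+O(\e).
\end{aligned}
\end{equation}

Next we show that $V$ is locally close to a constant equilibrium at most points. Let $\Omega(t,x)$ be the supremum of $|V-(W(t,x),0)|$ over the cylinder \eqref{cyl}.

\begin{lem}\label{L5}
For small $\e$, uniformly in $|k|\le k_*$,
\[
X(\Psi)\le C,\qquad\e^{d+1}\int_0^\infty\!\!\int\Omega^2\Psi_\e\le C\e.
\]
\end{lem}
\begin{proof}
Take $\psi=\Psi$ and $t_1=2\tau$. Then $X_0(\Psi)$ is bounded, and so is $I(\Psi)$, by \eqref{I}. Since $X(\Psi)$ is finite, \eqref{main} gives the first bound. It follows from \eqref{Xi} that $\e^d\iint\Xi_k\Psi_\e\le C$.

By \eqref{concl}, there is $C'\ge1$ such that $\Omega\le C'(|W-k|+\Xi_k)$ for every $|k|\le k_*$. Thus $\Xi_k\ge\Omega/(2C')$ whenever $|k-W|\le\Omega/(2C')$. All these $k$ lie in $[-k_*,k_*]$, because $|W|\le k_*/2$ and $\Omega\le k_*$. Hence
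\[
\Omega^2\le C\int_{-k_*}^{k_*}\Xi_k\,dk,
\]
and the second bound follows.
\end{proof}

The last lemma deals with the initial layer.

\begin{lem}\label{L6}
For fixed $t_1$ and compactly supported $\psi$, as $\e\to0$,
\[
X_0(\psi)\to0,\qquad\e^d\int_{t_1-\tau}^{t_1}\!\int|y|\,\psi_\e\to\tau\int|w_0-k|\,\psi(0,x)\,dx.
\]
\end{lem}
\begin{proof}
The data $V_0^\e$ are bounded and converge in $L^2_{\rm loc}$. Apply \eqref{cone} to $V$ and $V(\cdot,\cdot+\zeta)$. For each $\rho>0$ we get
\[
\e^d\int_{B(0,\rho/\e)}|V(t,x+\zeta)-V(t,x)|^2dx\to0,
\]
uniformly for $t\le t_1$ and $|\zeta|\le R+2$. Each of the three quantities
\begin{gather*}
\Sigma(t,x)\le\int_{B(0,R+1)}|W(t,x+\zeta)-W(t,x)|\,d\zeta,\qquad W(0,x)-w(0,x),\\
W_t(t,x)=-\int\nabla\phi(\zeta)\cdot\big(\Phi(V(t,x-\zeta))-\Phi(V(t,x))\big)\,d\zeta
\end{gather*}
is bounded by an average of such differences. So all three tend to zero in the same mean sense. Since $w^\e_0\to w_0$, both limits follow.
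\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We have $|v|+|w-W|\le2\Omega$. Lemma \ref{L5} therefore gives the bound on $z^\e-z_e(w^\e)$. It also shows that, in the original variables, $W$ and $w^\e$ generate the same Young measure $\nu$ along any subsequence.

For $|k|\le k_*$ we claim that
\begin{equation}\label{flux}
\big|\varsigma\cJ-\mathbf m|W-k|+\tau q_k(W)\big|\le C\Omega.
\end{equation}
Use \eqref{Jc} with $\lambda=W(t,x)$. If $|W-k|>\Omega$, then $\varsigma=\sgn(W-k)$ and \eqref{flux} follows. Otherwise every term in \eqref{flux} is $O(\Omega)$.

Let $\psi\ge0$ be compactly supported. Insert \eqref{flux} into \eqref{I}; the terms containing $\mathbf m$ cancel. By Lemmas \ref{L5} and \ref{L6}, $I(\psi)$ converges to $-\tau$ times the left side of \eqref{kru}. By the same lemmas and \eqref{main}, this limit is at most $Ce^{-\gamma t_1}$. Letting $t_1\to\infty$ proves \eqref{kru} for $|k|\le k_*$.

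For $|k|>k_*$, the entropy and its flux differ by constants, on the support of $\nu$, from those for $k=\pm k_*$. So \eqref{kru} holds for every $k$. By Theorem \ref{mv}, $\nu$ is the Dirac mass at the Kruzhkov solution. The family $w^\e$ is bounded and the limit is unique, so the whole family converges in $L^p_{\rm loc}$.
\end{proof}

\section{Applications}\label{s6}
Our first example is the Jin--Xin system \cite{JX}
\begin{equation}\label{jx}
w_t+\dv z=0,\qquad z_t+a^2\nabla w=\frac1\e\big(f(w)-z\big),\qquad z\in\R^d,
\end{equation}
with $a>0$ and an arbitrary smooth flux $f$.

\begin{thm}
If $|f'(\bar w)|<a$, then Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1} hold for \eqref{jx} at $\bar U=(\bar w,f(\bar w))$, in every dimension.
\end{thm}
\begin{proof}
(H1) is clear, and $S=\operatorname{diag}(a^2,I)$ is a symmetrizer. Put $b=f'(\bar w)$. The eigenvectors in (H4) are multiples of $(1,\pm a\omega)$, and the vectors $(0,\zeta)$ with $\zeta\perp\omega$. On them the quadratic form equals $\pm a\,b\cdot\omega-a^2$ and $-|\zeta|^2$, and both are negative.

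The eigenvalues in (H3) are $-1$ (when $d\ge2$) and the roots of $\lambda^2+\lambda+ib\cdot\xi+a^2|\xi|^2=0$. The small root is $-ib\cdot\xi+(b\cdot\xi)^2-a^2|\xi|^2+O(|\xi|^3)$. A purely imaginary root would require $(b\cdot\xi)^2=a^2|\xi|^2$, which is impossible for $\xi\ne0$. So (H3) follows by continuity.
\end{proof}

The second example is quasilinear. Shallow water on an inclined plane with Ch\'ezy friction obeys the Saint-Venant equations
\begin{equation}\label{sv}
\left\{\begin{aligned}
&h_t+\dv(h\mathbf u)=0,\\
&(h\mathbf u)_t+\dv(h\mathbf u\otimes\mathbf u)+\nabla\frac{h^2}{2\,\mathrm{Fr}^2}=\frac1\e\big(he_1-|\mathbf u|\mathbf u\big).
\end{aligned}\right.
\end{equation}
Here $x\in\R^2$, $h$ is the depth, $\mathbf u$ is the velocity and $\mathrm{Fr}$ is the Froude number of the uniform flow $h=1$, $\mathbf u=e_1$. The equilibria are $\mathbf u=\sqrt h\,e_1$, and \eqref{scl} is the kinematic wave equation
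\begin{equation}\label{kw}
h_t+(h^{3/2})_{x_1}=0.
\end{equation}

\begin{thm}
If $0<\mathrm{Fr}<2$, then Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1} hold for \eqref{sv} at the uniform flow. In particular, the depth converges to the entropy solution of \eqref{kw} for all times.
\end{thm}
\begin{proof}
Put $a=1/\mathrm{Fr}>1/2$. We have $D_zg=-\operatorname{diag}(2,1)$, which gives (H1). In the variables $(h,\mathbf u)$, the matrix $\operatorname{diag}(a^2,h,h)$ is a symmetrizer. With $D=\partial_t+\partial_1$, the linearized system is
\[
Dh+\dv\mathbf u=0,\qquad Du_1+a^2\partial_1h=h-2u_1,\qquad Du_2+a^2\partial_2h=-u_2.
\]
On the eigenvectors $(1,\pm a\omega)$, the form in (H4) equals $\pm a\omega_1-a^2(1+\omega_1^2)$, which is negative because $a>1/2$. It is also negative on $(0,\omega^\perp)$.

With $s=\lambda+i\xi_1$, the dispersion relation is
\[
s+\frac{i\xi_1+a^2\xi_1^2}{s+2}+\frac{a^2\xi_2^2}{s+1}=0.
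\]
Its small root is $-\frac i2\xi_1-\frac12(a^2-\frac14)\xi_1^2-a^2\xi_2^2+O(|\xi|^3)$. It remains to exclude purely imaginary roots for $\xi\ne0$. If $\xi_1=0$, the real part of the equation forces $\xi_2=0$. Otherwise write $s=-i\rho\xi_1$ with $\rho$ real. The real part gives $\rho\ge2a^2>1/2$. Eliminating $\xi_2$ between the real and imaginary parts gives
\[
4\rho-2=-\rho\,\xi_1^2(\rho^2-\rho+a^2).
\]
The left side is positive and the right side is negative, a contradiction. So (H3) holds.
\end{proof}

The bound $\mathrm{Fr}<2$ is sharp, in the sense that the uniform flow is linearly unstable for $\mathrm{Fr}>2$. This can be read from the small root above.

\section{Appendix}\label{s7}
We use the notation $M(\zeta)$ and $b$ of Section~\ref{s3}, and write $A^0=A^0(V_k)$, $A(\omega)=\sum_j\omega_jA^j(V_k)$ and $L=-A^0D\tilde G(V_k)$. Part (i) below is the compensating matrix of \cite{SK}. We include its construction because $L$ need not be symmetric or nonnegative.

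\begin{prop}\label{spec}
If $k_0$ is small, the following hold uniformly for $|k|\le k_0$.
\begin{itemize}
\item[(i)] There is a real skew-symmetric matrix $\tilde K(\omega)$, continuous on $\mathbb S^{d-1}$, with $[\tilde K(\omega)A(\omega)+L]'\ge cI$.
\item[(ii)] For $\zeta\in\mathbb C^d$ near $0$, $M(\zeta)$ has a simple eigenvalue $H(\zeta)$ with projector $\Pi(\zeta)$. Both are holomorphic, $\Pi(0)=e_1e_1^\top$, and
\[
|e^{tM(\zeta)}-e^{tH(\zeta)}\Pi(\zeta)|\le Ce^{-ct}.
\]
The function $H_0(\zeta)=H(\zeta)+b\cdot\zeta$ is real for real $\zeta$. It vanishes at $0$ together with its gradient, and $D^2H_0(0)\ge cI$.
\item[(iii)] $|e^{tM(i\xi)}|\le C\exp(-c\min(1,|\xi|^2)t)$ for $\xi\in\R^d$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Take $k=0$, and choose coordinates in which $A^0=I$. Fix $\omega$, and let $\lambda_l$ and $\Pi_l$ be the distinct eigenvalues and the eigenprojectors of the symmetric matrix $A(\omega)$. The matrix
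\[
\tilde K=2\sum_{l\ne n}\frac{\Pi_l[L]'\Pi_n}{\lambda_l-\lambda_n}
\]
is skew-symmetric, and $[\tilde KA(\omega)+L]'=\sum_l\Pi_l[L]'\Pi_l$. This is positive definite by (H4). Positivity persists under small changes of $\omega$ and $k$, and under convex combinations of the matrices $\tilde K$. A partition of unity on the sphere gives (i).

(ii) By (H1), $0$ is a simple eigenvalue of $M(0)$, with left and right eigenvector $e_1$, and the other eigenvalues have negative real parts. Analytic perturbation theory gives $H$, $\Pi$, the estimate and $\nabla H(0)=-b$. The eigenvalue is real for real $\zeta$ because it is simple. The positivity of $D^2H_0(0)$ is the second part of (H3) for $k=0$, and it persists for small $k$.

(iii) For small $\xi$ this follows from (ii). For large $\xi$, the Hermitian form $\langle A^0Z,Z\rangle+|\xi|^{-1}\langle-i\tilde KZ,Z\rangle$ is comparable to $|Z|^2$. Along $Z'=M(i\xi)Z$, its derivative is
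\[
-2\langle[\tilde KA(\omega)+L]'Z,Z\rangle+O(|\xi|^{-1}|Z|^2).
\]
For the remaining $\xi$, use (H3) and compactness.
\end{proof}

The last proposition replaces the slow part of the semigroup by a nonnegative kernel.

\begin{prop}\label{ker}
There are $\theta_0\in(0,1)$ and a cube $\mathcal Q$ centred at $0$ with the following property. For every large $\tau$ there is a smooth probability density $P_\tau$ such that
\[
|\hat P_\tau(\xi)-e^{\tau H(i\xi)}|\le Ce^{-c\tau}\qquad(\xi\in\mathcal Q).
\]
Writing $x=\tau(b+\theta)$, it is supported in $|\theta|\le\theta_0$, and
\begin{gather*}
P_\tau\le C\tau^{-d/2}e^{-c\tau|\theta|^2},\qquad P_\tau\ge c\tau^{-d/2}\quad\text{if }|x-b\tau|\le\sqrt\tau,\\
|\nabla P_\tau|\le C(|\theta|+\tau^{-1/2})P_\tau+Ce^{-c\tau}\mathbf 1_{\{\theta_0/2\le|\theta|\le\theta_0\}}.
\end{gather*}
\end{prop}
\begin{proof}
Choose $\mathcal Q$ and $p_0>0$ so small that, for real $|p|\le p_0$, the Hessian $D^2H_0(p)$ is uniformly positive and
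\begin{equation}\label{re}
\operatorname{Re}H_0(p+i\xi)\le H_0(p)-c|\xi|^2\qquad(\xi\in2\mathcal Q).
\end{equation}
Let $\vartheta\in C_c^\infty(2\mathcal Q)$ be real and even, with $\vartheta=1$ on $\mathcal Q$. Define $\Gamma_\tau$ by $\hat\Gamma_\tau=\vartheta(\xi)e^{\tau H(i\xi)}$. It is real, has integral one, and satisfies $|\Gamma_\tau(x)|\le C\tau^{d+2}(1+|x|)^{-d-2}$.

Put $E(\zeta)=\exp\big(\tau(\theta\cdot\zeta+H_0(\zeta))\big)$. Let $p$ be real with $|p|\le p_0$, and suppose that $E(sp)\le1$ for $0\le s\le1$. By the Cauchy--Riemann equations and the divergence theorem,
\[
\frac d{ds}\int_{\mathcal Q}E(sp+i\xi)\,d\xi=-i\int_{\partial\mathcal Q}(p\cdot n)\,E(sp+i\xi)\,dS.
\]
By \eqref{re}, this is exponentially small. So is the contribution of $2\mathcal Q\setminus\mathcal Q$ to $\Gamma_\tau$. Thus
\begin{equation}\label{shift}
\Gamma_\tau(x)=(2\pi)^{-d}\int_{\mathcal Q}E(p+i\xi)\,d\xi+O(e^{-c_*\tau}),
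\end{equation}
with $c_*>0$ independent of $\theta$ and $p$. The same formula holds for $\nabla\Gamma_\tau$, with an extra factor $p+i\xi$ in the integral.

For $|\theta|\le\theta_0$, let $p$ solve $\nabla H_0(p)=-\theta$. Then $|p|\le C|\theta|$, and convexity gives $E(sp)\le1$. Moreover, $E(p)=e^{-\tau\mathcal I(\theta)}$ with $c|\theta|^2\le\mathcal I(\theta)\le C|\theta|^2$. Choose $\theta_0$ so small that $\mathcal I\le c_*/2$. By \eqref{re} and Laplace's method, uniformly in $|\theta|\le\theta_0$,
\begin{gather*}
\Gamma_\tau(x)=(2\pi\tau)^{-d/2}e^{-\tau\mathcal I(\theta)}\big((\det D^2H_0(p))^{-1/2}+O(\tau^{-1/2})\big),\\
|\nabla\Gamma_\tau(x)|\le C(|\theta|+\tau^{-1/2})\,\tau^{-d/2}e^{-\tau\mathcal I(\theta)}.
\end{gather*}
In particular, $\Gamma_\tau>0$ in this region when $\tau$ is large.

For $|\theta|\ge\theta_0/2$, take $p=-p_1\theta/|\theta|$ with a small fixed $p_1>0$. Then $E(sp)\le1$ and $E(p)\le e^{-c\tau}$, so \eqref{shift} gives $|\Gamma_\tau|\le Ce^{-c\tau}$. Interpolating with the polynomial bound, we see that the integral of $|\Gamma_\tau|$ over this region is exponentially small.

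Finally, set $P_\tau=c_\tau\chi(2\theta/\theta_0)\Gamma_\tau$, where $c_\tau=1+O(e^{-c\tau})$ normalizes the integral. Then $\|P_\tau-\Gamma_\tau\|_{L^1}\le Ce^{-c\tau}$, and all the stated bounds follow.
\end{proof}

\end{document}
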